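\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\pd}{\partial}
\newcommand{\un}{^{\mathrm u}}
\newcommand{\st}{^{\mathrm s}}
\DeclareMathOperator\Real{Re}
\DeclareMathOperator\Imag{Im}
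\DeclareMathOperator\dist{dist}
\renewcommand\leq\leqslant
\renewcommand\geq\geqslant

\begin{document}

\title[Trigonometric potentials are separable or chaotic]{Trigonometric potentials on tori\\ are either separable or chaotic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which trigonometric polynomial potentials on a flat torus produce chaotic motion. In any dimension, either the variables separate in Cartesian coordinates or the topological entropy is positive on every high energy level (in dimension two, on all but a discrete set of them). The proof detects an exponentially small splitting of separatrices with no genericity, hyperbolicity or smallness assumption, and leaves no constant to be checked numerically. We illustrate the result with a particle in a square lattice, and obtain the analogous classification for potentials that oscillate rapidly in time.
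\end{abstract}
\maketitle

\section{Introduction}

Since Poincar\'e, a mechanical system that cannot be integrated has been expected to be chaotic. For a concrete Hamiltonian, however, the two properties are of very different difficulty. First integrals can often be excluded by algebraic arguments, whereas positive topological entropy requires the construction of real trajectories. Analytic integrability is now known to force zero entropy for geodesic flows~\cite{CJ,LLZ}, but no general principle goes in the opposite direction. On the two-torus, zero entropy yields invariant tori with all rotation vectors~\cite{GK,Sch}, and yet there are Finsler metrics of zero entropy with ergodic components of positive measure~\cite{Sch}.

The classical testing ground for this question is the natural system
\begin{equation}\label{H}
H(q,p)=\tfrac12|p|^2+V(q)\,,\qquad V(q)=\sum_k V_k\,e^{ik\cdot q}\,,
\end{equation}
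where $q$ ranges over a flat torus $\TT^n=\RR^n/\Lambda$ and $V$ is a real trigonometric polynomial. The finite set $S$ of nonzero vectors of the dual lattice with $V_k\neq0$ is the {\em spectrum}\/ of~$V$. We call $V$ {\em separable}\/ if any two vectors of~$S$ are parallel or orthogonal, so that $V$ is a sum of functions of single Cartesian coordinates. Kozlov and Treshchev~\cite{KT} proved that these are the only potentials for which~\eqref{H} is integrable with integrals polynomial in the momenta. Combot~\cite{Combot} extended this to rational integrals; see also~\cite{Henheik} for a deformation version. These theorems do not say whether the remaining systems are chaotic. Horseshoes are known to appear with high probability when $V$ is random of large degree~\cite{EPR}, but this gives no information on a given potential.

At high energy, \eqref{H} is an a priori stable system. Near a resonance it reduces to a pendulum with a fast forcing that is as large as the pendulum itself, and the splitting of separatrices is exponentially small. Enciso, Luque and Peralta-Salas~\cite{ELP} showed that this smallness disappears if the forcing also oscillates rapidly in space. For a fixed potential it has to be faced. The theory initiated by Lazutkin~\cite{Lazutkin} gives asymptotic formulas for large classes of systems~\cite{Gelfreich,BF,BFGS,Guardia}, under hypotheses on the equilibrium and on the complex singularities of its separatrix. These formulas prove splitting only if a certain coefficient is nonzero. In general that coefficient is a Stokes constant, which can vanish and has to be studied case by case (see~\cite{Gulkanov} for a recent instance).

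Our starting point is that one is free to choose the resonance. At the resonance of a longest vector $k_0\in S$, the other harmonics are small compared with the pendulum near the complex singularities of the separatrix, even though they are not small on the real domain. The leading one, say~$k$, contributes a multiple of
\[
\frac1{\Gamma(2\,k\cdot k_0/|k_0|^2)}\,,
\]
and in two dimensions the argument of~$\Gamma$ is positive unless $V$ is separable. The idea of using an extreme vector of the spectrum together with the next one is due to Kozlov and Treshchev, whose arithmetic condition describes the zeros of this expression. To convert it into a statement about real trajectories we must allow for degenerate equilibria, for chains of separatrices and for cancellations among several singularities. The outcome is the following classification:

\begin{theorem}\label{T.main}
Let $V$ be a real trigonometric polynomial on a flat torus of dimension $n\geq2$.
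\begin{enumerate}
\item If $V$ is separable, the flow of~\eqref{H} has zero topological entropy on every energy level.
\item Otherwise, there are a number $E_0$ and a set $\mathcal E\subset\RR$ without finite accumulation points such that the topological entropy on $\{H=E\}$ is positive for all $E>E_0$ outside~$\mathcal E$.
\end{enumerate}
One can take $\mathcal E=\emptyset$ if $n\geq3$, or if one of the longest vectors of the spectrum is primitive in the dual lattice.
\end{theorem}

Three comments are in order. First, the alternative depends only on which harmonics are present. Their amplitudes and phases play no role, and the statement contains no small parameter. Second, the periodic orbits whose separatrices we split need not be hyperbolic. Third, we do not obtain an asymptotic formula for the splitting. Cancellations are excluded by varying the energy, which is the origin of the set~$\mathcal E$, and we do not know whether this set can always be removed when $n=2$. The theorem is proved in Section~\ref{S.proof}.

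Combined with Katok's theorem on systems of positive entropy in low dimension~\cite{Katok}, it gives:

\begin{corollary}
The system~\eqref{H} has zero topological entropy on all sufficiently high energy levels if and only if $V$ is separable, and it is then Liouville integrable with integrals of degree at most two. If $n=2$ and $V$ is not separable, there are transverse homoclinic orbits of arbitrarily high energy.
\end{corollary}

Section~\ref{S.ex} contains an example. The method also applies to the equation $\ddot q=-\nabla V(q,t/\ep)$, where $V$ is a trigonometric polynomial in space and time. In Section~\ref{S.time} we show that it is chaotic for all small~$\ep$ outside a discrete set, unless the potential is a sum of traveling waves in orthogonal directions (Theorem~\ref{T.time}).

\section{Proof of Theorem~\ref{T.main}}\label{S.proof}

If $V$ is separable, let $k_j$ be primitive vectors on the lines that contain the spectrum. Each angle $k_j\cdot q$ obeys an autonomous equation with one degree of freedom, and the components of~$p$ orthogonal to the spectrum are constant. The flow is thus a compact group extension of a product of flows of zero entropy, so its entropy is zero~\cite{Bowen}. From now on $V$ is not separable. Steps~1--4 concern the case $n=2$.

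\subsubsection*{Step 1: Reduction to a twist map}

Take Cartesian coordinates $(x,y)$ in which a longest vector of~$S$ is $(\al,0)$, with $\al>0$. After rescaling space and time by a common factor, $\Lambda$ is generated by $v=(0,2\pi)$ and $v'=(\ell,\ell')$, with $\ell>0$. Then
\[
V=\sum_{k=(\nu,m)}V_k\,e^{i(\nu x+my)}\,,\qquad m\in\ZZ\,.
\]
The average $W(x)$ of $V$ over~$y$ is $\ell$-periodic. We add a constant to~$V$ so that $\max W=0$. The harmonics of~$V$ have the following properties:
\begin{itemize}
\item[(H1)] $(\al,0)$ is a harmonic, and all harmonics satisfy $|\nu|\leq\al$.
\item[(H2)] The nonzero~$m$ for which $(\al,m)$ is a harmonic have the same sign.
\item[(H3)] Some harmonic has $\nu m\neq0$.
\end{itemize}
Here (H2) holds because there are no such~$m$; we need this generality in Section~\ref{S.time}.

On the level $E=1/(2\ep^2)$, the trajectories with $\dot y>0$ and bounded $p:=\dot x$ can be parametrized by~$y$. They solve Hamilton's equations for $\ep K$, where
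\begin{equation}\label{K}
K:=\ep^{-2}\Phi(\ep^2h)\,,\qquad h:=\tfrac12p^2+V(x,y)\,,
\end{equation}
and $\Phi(u)=1-\sqrt{1-2u}$. In Steps~2--4, $\Phi$ can be any real analytic function with $\Phi(u)=u+O(u^2)$.

Let $F$ be the flow map from $y=0$ to $y=2\pi$, and set $\de:=2\pi\ep$. This map preserves area, is analytic in $(x,p,\ep)$ near $\ep=0$, and has first component $x+\de(p+O(\ep))$. Hence for each~$x$ there is a unique solution with bounded~$p$ that starts and ends at~$x$. Its normalized action
\[
A(x,\ep):=\frac1\de\int(p\,dx-\ep K\,dy)=-W(x)+O(\ep)
\]
is analytic, and $\de\,\pd_xA$ is the increment of~$p$ along this loop. The length of the loop in the Jacobi metric $2(E-V)(dx^2+dy^2)$ is $2\pi/\ep+\de A$. A shortest closed geodesic in the class~$v$ has duration $O(\ep)$, and therefore $p=O(\ep)$. So these geodesics correspond to the global minima of $A(\cdot,\ep)$.

These geodesics are permuted by the translation~$v'$. For small~$\ep>0$, the minima in a bounded interval are given by finitely many convergent Puiseux series, since they form a subanalytic set. We can therefore choose two consecutive minima $x_-(\ep)<x_+(\ep)$ whose limits $x_\pm(0)$ are distinct zeros of~$W$. Let $z_\pm$ be the corresponding fixed points of~$F$. The \L ojasiewicz inequality~\cite{vdDM} gives a constant~$C$ such that
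\begin{equation}\label{Loj}
A-\min A\geq\rho^C\quad\text{on }[x_-,x_+]\,,\qquad \rho:=\ep\,(x-x_-)(x_+-x)\,.
\end{equation}
Replacing $V(x,y)$ by $V(x,-y)$ does not change $W$, $A$ or~$x_\pm$.

\begin{proposition}\label{P.split}
Assume {\rm(H1)--(H3)} and fix $P>0$. After replacing $y$ by~$-y$ if necessary, the following holds for all small $\ep>0$ outside a set that can only accumulate at~$0$: there is no continuous $F$-invariant graph over $(x_-,x_+)$, contained in $\{|p|\leq P\}$, on which $F$ increases~$x$. If $\al\ell=2\pi$, this holds for all small $\ep>0$.
\end{proposition}

The condition $\al\ell=2\pi$ means that $(\al,0)$ is primitive. The proof of the proposition takes up the next three steps.

\subsubsection*{Step 2: The normal form and the displacement function}

We use a large integer~$M$, to be fixed in Step~4, and set $N:=\lceil10M/\ka\rceil$, where $\ka\in(0,1)$ depends only on~$V$ and is fixed in Step~3. Exponents denoted by~$C$ do not depend on~$M$, but the constants implicit in $O(\cdot)$ and the threshold for~$\ep$ may. A quantity is {\em negligible}\/ if it is $O(\ep^{M/2-C})$.

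We repeatedly use the following stability estimate.
\begin{itemize}
\item[(S)] Let $\mathcal X$ be an autonomous holomorphic Hamiltonian field in two variables. Consider an orbit along a path of complex time of length at most $Q\geq2$. Suppose that $|\mathcal X|\geq1/Q$ on the orbit and $|\mathcal X|\leq Q$ in its $1/Q$-neighborhood. Then the linearized flow between any two points of the path is bounded by~$Q^C$. A holomorphic perturbation of size $\eta\leq Q^{-C}$ of the field (possibly time-dependent) and of the initial point moves the orbit by at most $Q^C\eta$.
\end{itemize}
Indeed, complete $\mathcal X$ to a frame of determinant one with a Hermitian-orthogonal vector. In this frame the variational equation is strictly triangular, with coefficient at most~$Q^C$. This gives the first claim, and the second follows by variation of constants.

Let us average~\eqref{K} over~$y$ to order~$N$, using the time-one flows of Hamiltonians $\ep^j\chi_j$ of zero mean. This gives a symplectic change of variables~$\Psi_y$, periodic in~$y$, that transforms $K$ into
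\[
J+O(\ep^N)\,,\qquad J=\sum_{j<N}\ep^jJ_j(x,p)\,.
\]
By induction, $\chi_j$ and $J_j$ are polynomials in~$p$ and $v_k:=V_ke^{i(\nu x+my)}$ whose coefficients do not depend on the~$V_k$. If $p$ has weight~1 and $v_k$ has weight~2, they are homogeneous of weights $j+1$ and $j+2$. Consequently, if $\si>0$ bounds $|p|$ and all the $|v_k|^{1/2}$, and $|\ep|\si$ is small, then
\begin{equation}\label{NF}
\Psi_y-\mathrm{id}=\big(O(\ep\si),O(\ep\si^2)\big)\quad\text{and the remainder is }O\big(\si^2(\ep\si)^N\big)\,.
\end{equation}
This holds for complex values of all the variables and uniformly in the~$V_k$, because the substitution $(p,V_k,\ep)\to(p/\si,V_k/\si^2,\ep\si)$ reduces it to the case $\si=1$.

The monomials of~$J$ have total frequency zero in~$y$, so $J$ does not change if each $V_k$ is replaced by $V_ke^{-mY}$. If $V$ does not depend on~$y$, then $\Psi_y=\mathrm{id}$ and $J$ is a Taylor polynomial of~$K$, which is a function of~$h$. These two facts and the weights give $J_0=\frac12p^2+W$ and $J_1=0$.

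We now adapt $J$ to the fixed points, which may be degenerate.

\begin{lemma}\label{L.ref}
One can add to~$J$ a real polynomial in $(x,p)$ of degree at most~$4M$, whose coefficients are $O(\ep^N)$ and are convergent Puiseux series in~$\ep$, so that the sum~$J_*$ has the following properties. The flow $\phi^s$ of $H_*:=J_*\circ\Psi_0^{-1}$ satisfies
\begin{equation}\label{flat}
F-\phi^\de=O\big(\ep^N\dist(\cdot,\{z_-,z_+\})^M\big)
\end{equation}
on bounded complex sets. Moreover, it has an orbit $z(s)$ from $z_-$ to~$z_+$, with energy $e_0:=-\min A=O(\ep)$, along which $dx/ds\geq\rho^C$.
\end{lemma}

\begin{proof}
In the normalizing coordinates, $F$ differs from the time-$\de$ map of~$J$ by $O(\ep^{N+1})$. Hence $\nabla J=O(\ep^N)$ at the fixed points. The action of a closed orbit is invariant under the change of variables, so also $J=e_0+O(\ep^N)$ there. After a correction of size $O(\ep^N)$, both points are critical with value~$e_0$.

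The $M$-jets at~$z_\pm$ of $F$ and of the time-$\de$ map now belong to the Lie group of jets of area-preserving maps that fix this point. They are close to the identity and differ by $O(\ep^{N+1})$, so their logarithms also differ by $O(\ep^{N+1})$. The two jets therefore agree after changing the $(M+1)$-jet of the Hamiltonian by $O(\ep^N)$. As $x_+-x_-$ is bounded below, Hermite interpolation realizes all these corrections at once, and~\eqref{flat} follows.

The function $H_*$ is uniformly convex in~$p$ on bounded real sets. Set
\[
U(x):=e_0-\min_pH_*(x,p)\,,
\]
and define $A_*$ as~$A$, with $\phi^\de$ in place of~$F$. The functions $A$ and~$A_*$ agree at~$x_\pm$, and by~\eqref{flat} their derivatives differ by $O(\ep^{N-2}\dist(x,\{x_-,x_+\})^M)$. A short orbit segment minimizes the action, so comparison with the constant curve gives $A_*(x)\leq-\min_pH_*(x,p)$. By~\eqref{Loj}, for large~$M$,
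\[
U\geq A_*-\min A\geq\tfrac12\rho^C\quad\text{on }[x_-,x_+]\,.
\]
The upper branch of $\{H_*=e_0\}$ is thus a graph joining $z_-$ to~$z_+$, and on it $\pd_pH_*$ is comparable to~$\sqrt U$.
\end{proof}

The zeros of~$W$ divide $(x_-(0),x_+(0))$ into finitely many intervals. Choose points $x_1<\dots<x_{i_0}$, one in each of them, with $W'(x_i)\neq0$. Let $t_i(\ep)$ be the time at which $z$ crosses $x=x_i$, normalized by $t_1=0$. As $\ep\to0$, $z(t_i+s)$ converges to the separatrix
\[
\frac{dx^i}{ds}=\sqrt{-2W(x^i)}\,,\qquad x^i(0)=x_i\,,
\]
and $t_{i+1}-t_i\to\infty$.

Let us describe the complex singularities of~$x^i$. In a half-plane where $\Imag x$ is large and negative, the function $w(x):=\int_{-i\infty}^x(-2W)^{-1/2}dx$ is well defined, and its inverse satisfies
\begin{equation}\label{sing}
x=c_0+\frac{2i}\al\log(iw)+O(|w|^\beta)\,,\qquad V_{(\al,0)}\,e^{i\al c_0}=-\frac2{\al^2}\,,
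\end{equation}
for some $\beta>0$. Since $dw/ds=1$, a solution that enters this half-plane has a singularity nearby. The same holds for large positive $\Imag x$, with $-x$ in place of~$x$. By Liouville's theorem, $x^i$ is therefore not entire.

Consider the largest strip $|\Imag s|<a_i$ to which $x^i$ extends. The solution continues across any boundary point at which $|\Imag x^i|$ does not tend to infinity. The other boundary points are isolated, by~\eqref{sing}. They also have bounded real part, because an orbit that starts close enough to an equilibrium stays close to it for complex times of any given size. Hence there are finitely many of them, and at least one on the line $\Imag s=a_i$.

Let $a:=\min a_i$, and let $s_1,s_2,\dots$ be the singularities with imaginary part~$a$ of all the~$x^i$. If $s_j$ belongs to~$x^i$, set $\hat s_j:=t_i+s_j$. We number them by increasing $\Real\hat s_j$. When $\al\ell=2\pi$, $W$ is a cosine plus a constant and $x_\pm(0)$ are consecutive zeros of~$W$, so there is only one~$s_j$.

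Finally, set $s_-:=-S_0$ and $s_+:=t_{i_0}+S_0$ for a large constant~$S_0$. Then $z(s)$ is holomorphic and close to~$z_\mp$ on the half-strips
\[
\{\Real s\leq s_-+1,\ |\Imag s|\leq a+1\}\,,\qquad \{\Real s\geq s_+-1,\ |\Imag s|\leq a+1\}\,.
\]
We write $\rho(s)$ for the value of~$\rho$ at $z(\Real s)$.

\begin{lemma}\label{L.curves}
On these half-strips there are holomorphic solutions $Z\un$ and $Z\st$, respectively, of $F(Z(s))=Z(s+\de)$ with $|Z-z|\leq\rho^{M/2}$. For real~$s$ they are real and depend analytically on~$s$ and on small $\ep>0$.
\end{lemma}

\begin{proof}
Write $Z\un=z+\xi$. The equation reads $\xi(s+\de)=D\phi^\de(z(s))\,\xi(s)+\cN(s,\xi(s))$. For $|\xi|\leq\rho^{M/2}$, \eqref{flat} gives $\cN=O(\rho^M)$ and $\pd_\xi\cN=O(\rho^{M/2})$. We solve
\[
\xi(s)=\sum_{l\geq1}D\phi^{(l-1)\de}\big(z(s-(l-1)\de)\big)\;\cN\big(s-l\de,\xi(s-l\de)\big)\,.
\]
By Lemma~\ref{L.ref}, the orbit~$z$ spends a time at most $\varrho^{-C}$ in $\{\rho\geq\varrho\}$. By~(S), the linear operator in the $l$th term is therefore bounded by $\rho(s-l\de)^{-C}$. A dyadic decomposition in~$\rho$ gives $\sum_l\rho(s-l\de)^b=O(\rho(s)^{b-C})$ for all large~$b$. So the right-hand side is a contraction of the ball $|\xi|\leq\rho^{M/2}$ in the corresponding weighted norm.

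It remains to discuss the dependence on~$\ep$. The Taylor coefficients of~$U$ at~$x_-$ are Puiseux series, so its order of vanishing $2l_0\leq C$ is the same for all small~$\ep>0$. Near~$x_-$, the motion along~$z$ is then $dx/ds=(x-x_-)^{l_0}g(x,\ep)$ with $g$ analytic and positive. For complex~$\ep$ near a given positive value and $s$ near~$-\infty$, $|x-x_-|$ still tends monotonically to zero, with derivative comparable to $|x-x_-|^{l_0}$. The contraction thus works there with $|x-x_-|$ in place of~$\rho$, uniformly in~$\ep$, and its fixed point is holomorphic in~$\ep$. Iterating~$F$ covers the remaining real values of~$s$. The argument for~$Z\st$ is the same.
\end{proof}

Let $\cW\un$ and $\cW\st$ be the real invariant curves obtained by iterating these parametrizations. By~(S) and Cauchy's estimates, their initial arcs are graphs $p=P\un(x,\ep)$ and $p=P\st(x,\ep)$, which extend from~$x_-$ and from~$x_+$, respectively, past a fixed neighborhood of~$x_1$. On this neighborhood, the {\em displacement function}
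\[
\cD(x,\ep):=P\un(x,\ep)-P\st(x,\ep)
\]
is analytic in~$x$ and in small $\ep>0$.

\begin{lemma}\label{L.unique}
If there is an invariant graph as in Proposition~\ref{P.split}, then $\cD(\cdot,\ep)\equiv0$.
\end{lemma}

\begin{proof}
Take $\bar x$ near~$x_1$, and consider the region between this graph and~$\cW\un$ over $(x_-,\bar x]$. The map~$F^{-1}$ preserves both graphs and their sides, and decreases~$x$ on them. Its first component is monotone in~$p$. Hence it sends the region into the part of it that lies over $(x_-,\bar x']$, for some $\bar x'<\bar x$. Since area is preserved, the graphs agree on $[\bar x',\bar x]$. The same argument with~$F$ applies to~$\cW\st$.
\end{proof}

By analyticity, the first assertion of Proposition~\ref{P.split} follows once we show that $\cD$ does not vanish identically in $(x,\ep)$.

\subsubsection*{Step 3: The passage near a singularity}

From now on $F$, $z$, $Z\un$ and~$Z\st$ are written in the normalizing coordinates. Fix a singularity~$s_j$ of~$x^i$. Changing the signs of $x$ and~$p$ if necessary, we assume that it has the form~\eqref{sing}.

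Given a small $\ep_1>0$, we let $\ep$ range over the complex disk
\[
\Delta:=\{|\ep-\ep_1|\leq\ep_1/100\}\,.
\]
Let $R$ be the multiple of~$2\pi$ closest to $\ep_1^{-\ka}$, and set $Y:=\pm\ka_0\log(1/\ep_1)$. By~(H2), we can choose the sign so that $mY\geq0$ for all harmonics $(\al,m)$. In the inner variables
\[
X:=x-c_0-\frac{2i}\al\log\ep\,,\qquad u:=\ep p\,,
\]
the system is again of the form~\eqref{K}, with $\ep$ replaced by~1 and $V_k$ replaced by
\[
\la_k:=V_k\,e^{i\nu c_0}\,\ep^{2-2\nu/\al}\,.
\]
On the line $\Imag y=Y$ the coefficients become $\mu_k:=\la_ke^{-mY}$. They have size~$\ep_1^{\beta_k}$, where
\[
\beta_k:=2-2\nu/\al\pm\ka_0m\,.
\]
We fix $\ka_0<\frac12$ so small that the $\beta_k$ are distinct, are positive for $k\neq(\al,0)$, and are smaller for harmonics with larger~$\nu$. Decreasing the exponent~$\beta$ of~\eqref{sing}, we assume that it is less than~1 and than all the positive numbers among $\beta_k$ and $2-2\nu/\al$. We then take $\ka$ so small that the powers~$R^C$ that appear below are $o(\ep_1^{-\beta})$ and $o(\ep_1^{-|\beta_k-\beta_{k'}|})$ for $k\neq k'$.

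Let $k_*=(\nu_*,m_*)$ be the harmonic with the least~$\beta_k$ among those with $m\neq0$. As the spectrum is symmetric, (H3) gives $\nu_*>0$. Changing $y$ to~$-y$, and $Y$ to~$-Y$, reverses the sign of~$m_*$. We use this freedom once, to arrange that $m_*>0$ for the singularity~$s_1$.

If only the harmonic $(\al,0)$ is kept, the inner system has the solution
\begin{equation}\label{Liou}
X^0(\tau)=\frac{2i}\al\log(i\tau)\,,\qquad u^0(\tau)=\frac{2i}{\al\tau}\,,
\end{equation}
on the level $h=0$. It is defined off the positive imaginary axis, and (S) applies to it with $Q=R^C$ in the region $1\leq|\tau|\leq5R$.

Let us match~\eqref{Liou} with the orbit $z(t_i+s)$. This orbit is determined by its energy~$e_0$ and by its crossing of $x=x_i$, so it depends holomorphically on $\ep\in\Delta$. Away from the singularities, it is $O(\ep)$-close to the separatrix for bounded~$s$. Near~$s_j$ one can take $\si$ comparable to~$1/|w|$. Since $J_1=0$, the equations of~$J_*$ on the level~$e_0$ give
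\[
\frac{dw}{ds}=1+O\big(|\ep|+|\ep/w|^2\big)\,.
\]
Hence $w=s-s_j+O(\ep)$ as long as $|s-s_j|\geq|\ep|R/4$. By~\eqref{sing}, the coordinate~$X$ of the point $z(\hat s_j-i\ep R)$ equals $X^0(-iR+c)$, where $|c|\leq C_0-1$ for a constant~$C_0$.

Let $\hat z(\tau,e)$ be the nearby orbit of~$J_*$, with time $s=\ep\tau$ and energy $e_0+e$, that has this value of~$X$ at $\tau=-iR$. Thus $\hat z(\tau,0)=z(\hat s_j+\ep\tau)$. Recall that $J$ can be computed with the coefficients~$\mu_k$ instead of~$\la_k$. So~(S) shows that, in the inner variables,
\begin{equation}\label{match}
\hat z(\tau,e)=(X^0,u^0)(\tau+c)+O\big(R^C(\ep_1^\beta+\ep_1^2|e|)\big)
\end{equation}
for $\ep_1^2|e|\leq R^{-C}$ and for $\tau$ in
\[
\cU:=\{R/4\leq|\tau|\leq4R,\ \Imag\tau\leq R/8\}\,.
\]
The pair $(\tau,e)$ provides local coordinates in this region.

We define the transition map $\cT_j(\zeta,e)=(\zeta',e')$ as follows: the solution of~\eqref{K} that equals $\Psi_0\hat z(\zeta-R,e)$ at $y=-R$ equals $\Psi_0\hat z(\zeta'+R,e')$ at $y=R$. Take $|e|\leq1$, $|\Real\zeta|\leq5\pi$ and $-2R\leq\Imag\zeta\leq-R/2$. Then $\ep\si=O(1/R)$ all along the solution, so by~\eqref{NF} and~(S) the map is well defined and $\cT_j-\mathrm{id}$ is negligible.

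\begin{lemma}\label{L.kick}
The map $\cT_j$ extends holomorphically to $-2R\leq\Imag\zeta\leq-C_0-Y$. For $|\Real\zeta|\leq3\pi$ and $-\frac32R\leq\Imag\zeta\leq-\log(1/\ep_1)$, up to a negligible error,
\begin{equation}\label{Fourier}
\cT_j(\zeta,e)=(\zeta,e)+\sum_{m\geq1}\big(\cP_{j,m}(e),\cM_{j,m}(e)\big)\,e^{-im\zeta}\,.
\end{equation}
The coefficients are holomorphic in $|e|\leq1$ and $\ep\in\Delta$, and are bounded by $\ep_1^{-2-m}$. Furthermore, $|\cM_{1,m_*}(0)|\geq1$.
\end{lemma}

\begin{proof}
We replace the time interval $[-R,R]$ by the polygonal path with vertices
\[
-R\,,\quad -R+iY\,,\quad R+iY\,,\quad R\,.
\]
By the choice of~$Y$, the bound $\ep\si=O(1/R)$ holds for $\tau\in\cU$ and $\Imag y$ between 0 and~$Y$. For $\Imag\zeta\leq-R/2$, the solution therefore exists on the whole rectangle of times, and the change of path does not affect~$\cT_j$.

Now let $\Imag\zeta\leq-C_0-Y$. On the first side $\tau=\zeta+y$ stays in~$\cU$, so the solution follows~$\hat z$ up to a negligible error. On the horizontal side the system has coefficients~$\mu_k$, and $\Imag(\tau+c)\leq-1$. By~\eqref{match} and~(S), the solution stays within $O(R^C\ep_1^\beta)$ of $(X^0,u^0)(\tau+c)$. It ends in the domain of the coordinates $(\tau,e)$, and the normal form applies again on the last side. This defines the extension, and shows that $g:=\cT_j-\mathrm{id}$ is bounded by~$\ep_1^{-2}$.

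Replacing $\zeta$ by $\zeta+2\pi$ amounts, up to a negligible error, to advancing both endpoints by one period. So $g(\zeta+2\pi,e)-g(\zeta,e)$ is negligible. Apply Cauchy's formula
\[
g(\zeta,e)=\frac1{2\pi}\oint\frac{g(\xi,e)\,d\xi}{e^{i(\xi-\zeta)}-1}
\]
on the rectangle $|\Real(\xi-\zeta)|\leq\pi$, $-2R\leq\Imag\xi\leq-C_0-Y$. The bottom side and the sum of the vertical sides are negligible, and so is the effect of centering the top side at $\Real\xi=0$. Expanding the kernel on the top side gives a series in~$e^{-im\zeta}$, $m\geq0$, with coefficients
\[
\frac1{2\pi}\int_{\rm top}g(\xi,e)\,e^{im\xi}\,d\xi\,.
\]
The one with $m=0$ is negligible by Cauchy's theorem. This proves~\eqref{Fourier} and the upper bounds.

For the lower bound, take $j=1$, $e=0$ and $\zeta$ on the top side. Up to a negligible error, $\ep^2e'$ is the increment along the horizontal side of
\[
G:=\ep^2J\circ\Psi_y^{-1}\,.
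\]
Regard this increment as a function of the initial point and of independent parameters~$\mu_k$, $k\neq(\al,0)$. It is holomorphic and bounded in a polydisk of radius~$R^{-C}$ centered at the solution~\eqref{Liou} and $\mu=0$. It vanishes when all the $\mu_k$ with $m\neq0$ do, since $G$ is then a function of the conserved quantity~$h$. By Cauchy's estimates and the choice of~$\ka$, it therefore equals $\mu_{k_*}(D+o(1))$, where $D$ is its derivative in~$\mu_{k_*}$ at the center of the polydisk.

Set $r:=2\nu_*/\al>0$, and let $h$ refer to the inner system. At $\mu=0$ we have $G=h+O(h^2)$. The scaling behind~\eqref{NF} gives $\pd G/\pd v_k=O(1)$ in the inner variables. So at both endpoints the partial derivatives of $G$ and~$h$ with respect to~$\mu_{k_*}$ are $O(|e^{i\nu_*X^0}|)=O(R^{-r})$. We may thus compute~$D$ with $h$ in place of~$G$, with an error~$o(1)$. As $dh/dy=\pd_yh$ along solutions, writing $\tau_0:=\zeta+iY+c$ we get
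\[
D=im_*\int_{-R}^R\big(i(\tau_0+y)\big)^{-r}e^{im_*y}\,dy+o(1)=\frac{2\pi i\,m_*^r}{\Gamma(r)}\,e^{-im_*\tau_0}+o(1)\,.
\]
The last equality is the Laplace inversion formula, valid because $m_*>0$ and $\Imag\tau_0<0$. Integrating over the top side, we conclude that
\begin{equation}\label{Gamma}
\cM_{1,m_*}(0)=\ep^{-r}\,V_{k_*}e^{i\nu_*c_0}\Big(\frac{2\pi i\,m_*^r}{\Gamma(r)}\,e^{-im_*c}+o(1)\Big)\,,
\end{equation}
which tends to infinity as $\ep_1\to0$.
\end{proof}

\subsubsection*{Step 4: The contributions of the singularities do not cancel}

Suppose that $\cD\equiv0$. Let $I_1$ be the real interval $|\ep-\ep_1|\leq\ep_1/200$, and set $T:=C_1\log(1/\ep_1)$ with a large constant~$C_1$. From here on $m_*$ refers to~$s_1$. Define
\[
\eta:=\max\big\{|\cM_{j,m}(0)|\,e^{-mT}:\ \text{all }j,\ 1\leq m\leq m_*,\ \ep\in I_1\big\}\,.
\]
By Lemma~\ref{L.kick}, $\eta\geq\ep_1^{m_*C_1}$. The exponents~$C$ below do not depend on~$C_1$. We first fix~$C_1$, and then take $M$ so large that negligible quantities are~$o(\eta)$.

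For $\ep\in I_1$, let $l$ be the integer part of $(s_+-s_-)/\de$. We claim that the function $Z(s):=F^l(Z\un(s))$ continues holomorphically from the real axis to the rectangle
\[
|\Real s-s_-|\leq\de/2\,,\qquad 0\leq\Imag s\leq a-\ep T\,.
\]
The orbit~$z$ extends to the strip $0\leq\Imag s\leq a$ minus the disks of radius $\ep R/4$ centered at the points~$\hat s_j$. Estimate~(S) applies there between $s_-$ and~$s_+$, with $Q=\ep^{-C}$. This follows from Lemma~\ref{L.ref} on the real axis, from the bounded distortion of the flow in imaginary time away from the singularities, and from Step~3 near them. Thus $Z(s)-z(s+l\de)$ is negligible for $\Imag s\leq a-\ep R/2$.

For $\Imag s\geq a-\ep R$, we replace the block of iterates that passes below each~$\hat s_j$ by the extension of~$\cT_j$. The two definitions agree on the overlap. By~\eqref{Fourier}, each~$\cT_j$ moves points by $O(\ep^{C_1-3})$. Between the blocks, deviations from~$z$ grow at most by a factor~$\ep^{-C}$, and $J_*$ changes by a negligible amount. So at the ends of all the blocks, and between them, the iterates stay within $\ep^{C_1-C}$ of the orbit~$z$. This proves the claim.

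Near the segment $\Real s=s_+$, the curve parametrized by~$Z\st$ is a holomorphic graph of the energy~$J_*$ over the time of~$J_*$. As $\cD\equiv0$, the point $Z(s)$ lies on it for real~$s$, and hence on the whole rectangle. In particular, $J_*-e_0$ is negligible both at $Z\un(s)$ and at~$Z(s)$. The energy jumps in the blocks therefore add up to~$o(\eta)$.

Let us compute these jumps at $s=\ep\theta+i(a-\ep T)$, where $\theta$ ranges over a real interval of length~$2\pi$. The $j$th block is entered with
\[
\zeta=\theta-\frac{\Real\hat s_j}\ep-iT+o(1)\pmod{2\pi}\,.
\]
The terms of~\eqref{Fourier} with $m>m_*$ add up to $O(\ep^{(m_*+1)(C_1-1)-2})=o(\eta)$. The derivative of the series with respect to~$e$ is~$o(1)$. By induction on~$j$, each block is then entered with $e=O(\eta)$, and its energy jump is
\[
\sum_{m=1}^{m_*}\cM_{j,m}(0)\,e^{-mT}\,e^{im\Real\hat s_j/\ep}\,e^{-im\theta}+o(\eta)\,.
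\]
Summing over~$j$ and taking Fourier coefficients in~$\theta$, we find that
\begin{equation}\label{cancel}
\sum_j\cM_{j,m}(0)\,e^{-mT}\,e^{im\Real\hat s_j/\ep}=o(\eta)\,,\qquad 1\leq m\leq m_*\,,
\end{equation}
uniformly for $\ep\in I_1$.

If there is only one singularity, this already contradicts the definition of~$\eta$. In that case the argument can be run with $I_1=\{\ep_1\}$, so $\cD(\cdot,\ep_1)\not\equiv0$ for every small~$\ep_1$. This proves the last assertion of Proposition~\ref{P.split}.

In general, suppose that the maximum defining~$\eta$ is attained at $(j_0,m_0,\ep_2)$, and let $I_2\subset I_1$ be an interval of length~$\ep_1^{3/2}$ containing~$\ep_2$. The amplitudes $\cM_{j,m}(0)e^{-mT}$ are holomorphic and bounded on~$\Delta$. On~$I_1$ they therefore agree up to~$o(\eta)$ with Taylor polynomials of degree $O(\log(1/\ep_1))$. By Markov's inequality, the derivatives of these polynomials on~$I_1$ are $O(\eta\,\ep_1^{-1}\log^2(1/\ep_1))$. So the amplitudes are constant on~$I_2$ up to~$o(\eta)$.

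The phases, in contrast, oscillate on~$I_2$. For $j\neq j_0$, set $\psi(\ep):=|\Real(\hat s_j-\hat s_{j_0})|$. This function is a positive constant if the two singularities belong to the same separatrix, and tends to infinity as $\ep\to0$ otherwise. The times $t_i(\ep)$ are integrals of the globally subanalytic function $ds/dx$. By~\cite{CLR}, such integrals are polynomials in globally subanalytic functions of~$\ep$ and their logarithms. Hence $\psi$ is definable in the o-minimal structure $\RR_{\rm an,exp}$, so $\psi$ and $(\psi/\ep)'$ are monotone for small~$\ep$~\cite{vdDM}. In particular $\psi'\leq0$, which gives $|(\psi/\ep)'|\geq\psi/\ep^2$. Integration by parts then shows that the average of $e^{\pm im_0\psi/\ep}$ over~$I_2$ is $O(\ep_1^{1/2})$.

Now take $m=m_0$ in~\eqref{cancel}, multiply by $e^{-im_0\Real\hat s_{j_0}/\ep}$ and average over~$I_2$. We obtain $\eta=o(\eta)$. This contradiction completes the proof of Proposition~\ref{P.split}.

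\subsubsection*{Step 5: From the splitting to positive entropy}

Let $n\geq2$ be arbitrary. Choose two vectors of~$S$ that are neither parallel nor orthogonal, and let $\Pi$ be the plane they span. The harmonics of~$V$ that lie in~$\Pi$ form a nonseparable trigonometric polynomial~$\bar V$ on a two-torus. We apply Steps~1--4 to~$\bar V$, and fix a large energy $\bar E>\max V$ for which the conclusion of Proposition~\ref{P.split} holds. Let $d$ be the corresponding Jacobi distance on~$\Pi$.

For $n=2$ the passage to positive entropy is known~\cite{Mather,BR,GK}. We give a version of this variational argument that tolerates the remaining $n-2$ degrees of freedom.

Let $\ga_\pm$ be the lifts of the closed geodesics associated with~$x_\pm$, parametrized by arc length with $y$ increasing, and let $l_*$ be their period. We use the following classical facts~\cite{Morse,Bangert}. The curves~$\ga_\pm$ are globally minimizing. There exist minimizing geodesics asymptotic to~$\ga_-$ in the past and to~$\ga_+$ in the future, which we call {\em heteroclinics}. They are pairwise disjoint, and along each of them $x$ increases from one period of~$y$ to the next. Define the Busemann functions
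\[
B^-(q):=\lim_{t\to\infty}\big[d(\ga_-(-t),q)-t\big]\,,\qquad B^+(q):=\lim_{t\to\infty}\big[d(q,\ga_+(t))-t\big]\,,
\]
where both limits are nonincreasing. The union of the heteroclinics is the set of points of the open strip between $\ga_-$ and~$\ga_+$ at which the $v$-periodic function $B^-+B^+$ is minimal. At these points $B^\pm$ are differentiable, and $\nabla B^-=-\nabla B^+$ is tangent to the heteroclinic.

As the force is bounded, a trajectory that stays in a vertical strip of bounded width has bounded~$p$, so $y$ is monotone along it. By averaging, it follows the pendulum $\frac12p^2+W$ up to $O(\ep)$ for times of order one. Since $W'(x_1)\neq0$, a heteroclinic must have $p$ bounded below by a positive constant when $x$ is near~$x_1$, for otherwise $x$ would decrease over some period. So each heteroclinic crosses the line $x=x_1$ exactly once, transversally.

If the heteroclinics filled the strip, they would define a graph of the kind excluded by Proposition~\ref{P.split}. Hence there is a gap between two of them, and it meets the line $x=x_1$. We can therefore choose a segment $I$ of this line, of length~$2\pi$, whose endpoints do not lie on any heteroclinic.

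For $q,q'$ in compact subsets of the open strip and integers $L\to\infty$, we have
\begin{equation}\label{dist}
d(q,q'+v'+Lv)=B^+(q)+B^-(q')+Ll_*+c_*+o(1)\,,
\end{equation}
where $c_*:=\inf_{t,t'}[d(\ga_+(t),\ga_-(t')+v')+t-t']$ is finite. Indeed, any curve between these points meets~$\ga_+$ and then $\ga_-+v'$, which gives the lower bound. For the upper bound, pass through a pair of points that almost attains~$c_*$, translated by $\lfloor L/2\rfloor v$.

We now take the other degrees of freedom into account. The subspace~$\Pi^\perp$ is rational, so $\TT^n$ is covered by $\Pi\times\TT^{n-2}$, with coordinates $(q,w)$. For $n\geq3$, fix a unit vector $\om\in\Pi^\perp$ whose linear flow on~$\TT^{n-2}$ has dense orbits. For large~$\la$, consider the Lagrangian
\begin{equation}\label{Lag}
\tfrac12|\dot q|^2+\tfrac12|\dot w-\la\om|^2+\bar E-V(q,w)\,.
\end{equation}
It is bounded below by a positive constant. Up to a closed one-form, it is the Lagrangian of~\eqref{H} plus $E:=\bar E+\la^2/2$. So its local minimizers with free time are trajectories of energy~$E$. Let $d_\la$ be its minimal action with free time. For $n=2$ we set $E:=\bar E$ and $d_\la:=d$.

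\begin{lemma}\label{L.collapse}
As $\la\to\infty$, $d_\la((q,w),(q',w'))$ tends to $d(q,q')$, uniformly for bounded $q,q'$. The minimizers have bounded duration, and their projections to~$\Pi$ converge uniformly, along subsequences, to minimizing geodesics.
\end{lemma}

\begin{proof}
Along curves of bounded action the duration is bounded, and $\dot q$ and $\dot w-\la\om$ are bounded in~$L^2$. So $q$ and $w-\la\om t$ converge uniformly along a subsequence. Each harmonic of $V-\bar V$ has $k\cdot\om\neq0$, so its integral tends to zero by the Riemann--Lebesgue lemma. By lower semicontinuity, the lower limit of the action is at least the Jacobi length of the limit curve.

Conversely, follow a minimizing geodesic from $q$ to~$q'$ with $\dot w=\la\om$, and then remain at~$q'$. Given a small $\tau>0$, for large~$\la$ the linear flow comes within~$\tau$ of~$w'$ after an extra time between $\tau$ and~$2\tau$. Adding a constant velocity of size at most one during this time, we reach~$w'$ at an extra cost~$O(\tau)$.
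\end{proof}

Given a sequence $L_1,\dots,L_\nu\in\{L,L+2\}$, set
\[
I^i:=I+iv'+(L_1+\dots+L_i)\,v\,,\qquad 0\leq i\leq \nu\,.
\]
Minimize $\sum d_\la(\xi_{i-1},\xi_i)$ over $\xi_i\in I^i\times\TT^{n-2}$, and join the minimizing points by minimizers of~\eqref{Lag}.

We claim that, if $L$ is large and then $\la$ is large, the projection of this curve is uniformly close to a translated heteroclinic on a long arc around each~$\xi_i$ with $0<i<\nu$. The thresholds do not depend on~$\nu$ or on the sequence. Otherwise there would be counterexamples with $L\to\infty$ and with $\la\to\infty$ as fast as we wish. Translate $I^i$ back to~$I$ and pass to the limit. By~\eqref{dist} and Lemma~\ref{L.collapse}, the projection of~$\xi_i$ tends to a minimum point of $B^-+B^+$ on~$I$, which lies on a heteroclinic. The adjacent arcs tend to geodesic rays. By~\eqref{dist} again, near that point $B^-$ increases at unit rate along the incoming ray and $B^+$ decreases at unit rate along the outgoing one. So they are the two halves of the heteroclinic, which proves the claim.

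Heteroclinics cross~$I$ transversally and away from its endpoints. Hence every curve close enough to the one we have constructed, with the same endpoints, still meets the sets $I^i\times\TT^{n-2}$ in order. Our curve is therefore a local minimizer with free time. It is thus a trajectory of energy~$E$, and its duration is $O(\nu)$.

Suppose that two sequences first differ at an index $i<\nu$. The projections of the two points~$\xi_i$ lie on the same vertical line, at a distance between $2\pi$ and~$6\pi$. Along each trajectory $y$ is increasing up to a small error, and within this range of~$y$ the trajectory is close to a heteroclinic, which meets the line only once. So each trajectory stays at a fixed positive distance from the point~$\xi_i$ of the other. We have obtained $2^{\nu-1}$ trajectories that start in a compact set and separate pairwise within a time $O(\nu)$. A fixed fraction of them start close to one another, and these also separate after projecting to~$\TT^n$. The topological entropy on $\{H=E\}$ is therefore positive.

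For $n=2$ this applies to every large energy allowed by Proposition~\ref{P.split}. For $n\geq3$ it applies to $E=\bar E+\la^2/2$ for all large~$\la$, with $\bar E$ fixed. Theorem~\ref{T.main} follows.

\section{An example: A particle in a square lattice}\label{S.ex}

A standard model for a charged particle in a two-dimensional periodic electrostatic field is the potential
\[
V(q)=a_1\cos q_1+a_2\cos q_2+a_3\cos q_1\cos q_2\,,
\]
whose chaotic transport has been studied numerically, for instance in~\cite{GZR}. It separates along the coordinate axes if $a_3=0$, and along the diagonals if $a_1=a_2=0$.

In all other cases, the longest vectors of the spectrum are $(\pm1,\pm1)$, which are primitive. In the coordinates $x:=(q_1+q_2)/2$ and $y:=(q_1-q_2)/2$ of Step~1,
\[
V=\frac{a_3}2\cos2x+\frac{a_3}2\cos2y+a_1\cos(x+y)+a_2\cos(x-y)\,.
\]
Thus $\al=2$ and $\nu_*=1$, and the exponent in~\eqref{Gamma} is $r=1$. The pendulum is the one generated by the coupling term, however small $a_3$ is compared with $a_1$ and~$a_2$. By Theorem~\ref{T.main}, the entropy is positive on every sufficiently high energy level if and only if
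\[
a_3\,(a_1^2+a_2^2)\neq0\,.
\]

Likewise, consider any two waves $a\cos(k\cdot q)+a'\cos(k'\cdot q)$ in the plane, with $aa'\neq0$ and $k,k'$ linearly independent. On the torus whose dual lattice is generated by $k$ and~$k'$, both vectors are primitive. So the system is chaotic at all high energies unless $k\cdot k'=0$.

\section{Time-periodic potentials}\label{S.time}

We finally consider the equation
\begin{equation}\label{forced}
\ddot q=-\nabla_qV(q,t/\ep)\,,\qquad q\in\TT^n\,,
\end{equation}
where $V(q,\tau)$ is a real trigonometric polynomial, $2\pi$-periodic in~$\tau$. For $n=1$ this is the classical rapidly forced system with no small factor in front of the forcing, for which the Melnikov prediction can fail~\cite{BFGS}. Several harmonics can now share the largest wave number. This is the reason for hypothesis~(H2) and for the complex shift~$Y$ in Step~3.

\begin{theorem}\label{T.time}
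Let $n\geq1$. If
\[
V(q,\tau)=f_0(\tau)+\sum_jf_j(e_j\cdot q-c_j\tau)
\]
with orthonormal vectors~$e_j$ and real constants~$c_j$, then the period map of~\eqref{forced} has zero topological entropy on every compact invariant set. For any other~$V$, it has a compact invariant set of positive topological entropy for all small $\ep>0$ outside a set that can only accumulate at~$0$.
\end{theorem}

\begin{proof}
In the first case, a Galilean change of frame makes the system autonomous and separable. For the second, we discard the harmonics $e^{i(k\cdot q+l\tau)}$ with $k=0$, which exert no force.

Suppose first that $n=1$, with $q$ rescaled to be $2\pi$-periodic. Let $k_0$ be the largest wave number, and let $l_0$ be the least integer such that $(k_0,l_0)$ is a harmonic. In the variables
\[
x:=q+\frac{l_0}{k_0}\,\tau\,,\qquad y:=\frac\tau{k_0}\,,
\]
the harmonic $(k,l)$ becomes $(\nu,m)=(k,lk_0-kl_0)$. The equation takes the form~\eqref{K} with $\Phi(u)=u$ and with $k_0\ep$ in place of~$\ep$. Properties (H1) and~(H2) hold by the choice of $(k_0,l_0)$, and (H3) holds because $V$ is not a traveling wave. The minima of~$A$ now correspond to the periodic orbits of least action, and Proposition~\ref{P.split} applies.

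The two-dimensional case of Step~5 then goes through in the $(x,y)$-plane with the length replaced by the action. The facts on minimizers quoted there are in this setting those of Aubry--Mather theory~\cite{Bangert}. The resulting trajectories have uniformly bounded velocity, so their limits as $\nu\to\infty$ lie in a compact invariant set of positive entropy.

Now let $n\geq2$, and suppose that any two wave vectors~$k$ are parallel or orthogonal. The equation decouples into one-dimensional equations, and the potential of one of them is not a traveling wave. We apply the case $n=1$ to that equation, and take a periodic orbit of each of the others.

In the remaining case there are harmonics $(k,l)$ and $(k',l')$ whose wave vectors are neither parallel nor orthogonal. Let $\Pi$ be the plane spanned by $k$ and~$k'$, and define $b\in\Pi$ by $k\cdot b+l=k'\cdot b+l'=0$. Write the position as $\bar q+w+b\tau$, with $\bar q\in\Pi$ and $w\in\Pi^\perp$. For fixed~$\bar q$, the variables $(w,\tau)$ range over a torus of dimension $n-1$, and the average $\bar V(\bar q)$ of~$V$ over this torus is not separable. Choose $\om\in\Pi^\perp$ so that the linear flow of $(\om,1)$ on the torus has dense orbits. Choose $\bar E$ as in Step~5, and replace~\eqref{Lag} by
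\[
\tfrac12|\dot{\bar q}|^2+\tfrac12|\dot w-\om/\ep|^2+\bar E-V\,,\qquad \dot\tau=1/\ep\,.
\]
Its extremals are the solutions of~\eqref{forced}. Lemma~\ref{L.collapse} holds with $\la=1/\ep$ and the same proof, the waiting time being chosen so that $\tau$ takes the prescribed value. The rest of Step~5 is unchanged, and yields a compact invariant set of positive entropy for all small~$\ep$.
\end{proof}

\end{document}
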